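\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[left=3cm,top=3.4cm,right=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Bernoulli convolutions: dimension and absolute continuity]{Bernoulli convolutions: exponential bounds for the dimension, and absolute continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
C. Mosquera and P. Shmerkin showed that the Frostman exponent of a (biased) Bernoulli convolution with contraction ratio $a$ tends to $1$ at a polynomial rate as $a\uparrow1$. We prove that: (1) the error is in fact at most $\exp(-c(1-a)^{-4/3})$; (2) if Lehmer's conjecture holds, then the measure has a continuous density for every $a$ close to $1$; (3) unconditionally, the measure is absolutely continuous whenever $a$ is algebraic and the Garsia entropy exceeds $\log(1/a)$. In particular, the unbiased Bernoulli convolution is absolutely continuous for every rational $a\in(1/2,1)$.
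\end{abstract}

\maketitle

\section{Introduction and statement of results}

Given $a,p\in(0,1)$, let $\nu_a^p$ be the law of
\[
\sum_{j=0}^\infty X_ja^j,
\]
where the $X_j$ are independent, $\PP(X_j=1)=p$ and $\PP(X_j=0)=1-p$. Up to an affine map this is the usual biased Bernoulli convolution, and we write $\nu_a=\nu_a^{1/2}$. The Fourier transform of a measure $\mu$ is $\wh\mu(\xi)=\int e^{2\pi i\xi x}\,d\mu(x)$. Its \emph{Frostman exponent} $\dim_\infty(\mu)$ is the supremum of those $s$ for which $\mu([x-r,x+r])=O(r^s)$ uniformly in $x$. It is a lower bound for the Hausdorff dimension and for all $L^q$ dimensions.

A long-standing conjecture predicts that $\nu_a^p$ is absolutely continuous for all $a$ close to $1$. As evidence that applies to every such $a$, Mosquera and Shmerkin \cite{MS} proved that
\begin{equation}\label{eq:MS}
\inf_{p\in[p_0,1-p_0]}\dim_\infty(\nu_a^p)\ge1-C(p_0)(1-a)\log\frac1{1-a},
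\end{equation}
with the factor $1-a$ improved to $(1-a)^2$ when $p=1/2$. We are not aware of a better rate in the literature. Much more is known for most parameters. Shmerkin \cite{Sh} showed that $\nu_a$ has a continuous density for all $a\in(2^{-1/2},1)$ outside a set of dimension zero, and Varj\'u \cite{Va2} showed that $\nu_a$ has Hausdorff dimension $1$ for transcendental $a\in(1/2,1)$. Breuillard and Varj\'u \cite{BV1} deduced from Lehmer's conjecture that $\nu_a$ has Hausdorff dimension $1$ for all $a$ near $1$. For numerical bounds valid on the whole of $(1/2,1)$, see \cite{FF,KPV}.

Our first result makes the error in \eqref{eq:MS} superexponentially small.

\begin{thm}\label{thm:dim}
For every $p_0\in(0,1/2]$ there is $c=c(p_0)>0$ such that, for all $a$ close enough to $1$,
\[
\inf_{p\in[p_0,1-p_0]}\dim_\infty(\nu_a^p)\ge1-\exp\Big(-c\,(1-a)^{-4/3}\log\frac1{1-a}\Big).
\]
\end{thm}

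One would like to remove the error altogether, and even to have a continuous density. We show that there is only one possible obstruction. The \emph{Mahler measure} of a polynomial $q\prod_i(z-\alpha_i)$ is $|q|\prod_i\max(1,|\alpha_i|)$, and $M(\alpha)$ denotes the Mahler measure of the minimal polynomial of $\alpha$ over $\Z$. A real algebraic number $\alpha>1$ satisfies $M(\alpha)\ge\alpha$, with equality exactly for Pisot and Salem numbers. \emph{Lehmer's conjecture} states that the values $M(\alpha)>1$ do not accumulate at $1$. The natural large parameter for us is
\[
B=B(a,p)=\frac{p(1-p)}{\log(1/a)}.
\]

\begin{thm}\label{thm:dichotomy}
There are absolute constants $c,B_0>0$ such that, if $B\ge B_0$, then at least one of the following holds:
\begin{enumerate}
\item $\wh{\nu_a^p}\in L^1(\R)$, so that $\nu_a^p$ has a continuous density and $\dim_\infty(\nu_a^p)=1$;
\item there is a real algebraic integer $\alpha>1$ such that
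\[
|\alpha-1/a|\le\exp(-e^{cB}\deg\alpha),\qquad M(\alpha)\le\alpha^{1+e^{-cB}}\le a^{-2}.
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:continuous}
\textup{(i)} If Lehmer's conjecture holds, then there is $B_1$ such that $\nu_a^p$ has a continuous density whenever $B\ge B_1$. In particular, this is so for all $a$ close to $1$, uniformly in $p\in[p_0,1-p_0]$.

\textup{(ii)} Unconditionally, there is an absolute constant $C$ such that $\nu_a^p$ has a continuous density whenever $a$ is algebraic, $M(a)>a^{-2}$ and $B\ge C\log(2+\deg a+\log M(a))$.
\end{cor}

For algebraic parameters we can prove absolute continuity with no conjecture, and with no need for $a$ to be close to $1$. The \emph{Garsia entropy} is
\[
h(a,p)=\lim_{n\to\infty}\frac1nH\Big(\sum_{j<n}X_ja^j\Big)=\inf_n\frac1nH\Big(\sum_{j<n}X_ja^j\Big),
\]
where $H$ is Shannon entropy. All logarithms are natural.

\begin{thm}\label{thm:algebraic}
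If $a\in(0,1)$ is algebraic and $h(a,p)>\log(1/a)$, then $\nu_a^p$ is absolutely continuous. In particular, $\nu_a$ is absolutely continuous for every algebraic $a\in(1/2,1)$ that is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$, and hence for every rational $a\in(1/2,1)$.
\end{thm}

Some comments on these results are in order.
\begin{enumerate}
\item We do not prove the conjecture for all $a$ near $1$ unconditionally. The parameters that remain are those in the second alternative of Theorem \ref{thm:dichotomy}. They would include the reciprocals of Salem numbers close to $1$, if such numbers exist. Some Salem parameters are now known to give singular measures \cite{OA}, and even a drop in dimension \cite{CFMZ}.
\item The range $B\ge B_1$ in Corollary \ref{cor:continuous}(i) is optimal up to the value of $B_1$. Indeed, some interval of length $O(a^n)$ has mass at least $\max(p,1-p)^n$. A bounded density thus forces $\max(p,1-p)\le a$, and hence $B\ge1/3$.
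\item Kittle and Kogler \cite{KK2} recently obtained a continuous density for $\nu_a$ when
\[
1-a\le\Big(\frac{\min\{1,\log M(a)\}}{1+\deg a+\log M(a)}\Big)^3.
\]
Corollary \ref{cor:continuous}(ii) allows $\deg a$ and $\log M(a)$ to be exponentially large in $1/(1-a)$.
\item By Hochman's theorem \cite{Ho} (see also \cite{BV2}), for algebraic $a$ the Hausdorff dimension of $\nu_a^p$ is $\min\{1,h(a,p)/\log(1/a)\}$. So Theorem \ref{thm:algebraic} decides absolute continuity for all algebraic parameters apart from the critical case $h(a,p)=\log(1/a)$. Earlier explicit examples are due to Garsia \cite{Ga}, Varj\'u \cite{Va1}, Kittle \cite{Ki}, and Kittle and Kogler \cite{KK1}. The condition in \cite{KK1} is $1-a<c\min\{\log M(a),(\log\log M(a))^{-2}\}$.
\item The proofs of Theorems \ref{thm:dim} and \ref{thm:dichotomy} use only the bound \eqref{eq:majorant} below. They therefore apply to every homogeneous self-similar measure with ratio $a$, with $p(1-p)$ replaced by the product of the weights of two distinct maps.
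\end{enumerate}

In Section \ref{sec:pisot} we prove a finite version of a theorem of Pisot, and in Section \ref{sec:integral} we turn it into a bound for integrals of $|\wh{\nu_a^p}|$. Theorems \ref{thm:dim} and \ref{thm:dichotomy} follow in Section \ref{sec:near1}. Theorem \ref{thm:algebraic} is proved in Section \ref{sec:ac}, by combining a Fourier decay estimate (Section \ref{sec:decay}) with a sharp threshold argument (Section \ref{sec:threshold}).

Throughout, $\|y\|$ is the distance from $y$ to $\Z$, and
\[
\nu=\nu_a^p,\qquad\theta=1/a=e^{1/L},\qquad\kappa=p(1-p),
\]
so that $B=\kappa L$. Since $|1-p+pe^{2\pi iy}|^2=1-2\kappa(1-\cos2\pi y)$, we have
\begin{equation}\label{eq:majorant}
|\wh\nu(\xi)|\le\phi(\xi):=\exp\Big(-\kappa\sum_{j\ge0}(1-\cos2\pi a^j\xi)\Big).
\end{equation}
We often use that $1-\cos2\pi y\ge8\|y\|^2$. The letters $c,C$ denote positive constants that may change from line to line. They are absolute in Sections \ref{sec:pisot}--\ref{sec:near1}, and may depend on $a$ and $p$ afterwards.

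\section{Geometric progressions close to the integers}\label{sec:pisot}

Pisot proved that if $\sum_j\|x\vartheta^j\|^2<\infty$ for some $x\neq0$, then $\vartheta>1$ is a Pisot number; see \cite[Chapter I]{Sa}. The next proof starts with his use of Hankel determinants, and then controls the Mahler measure by comparing covolumes. By a \emph{recurrence sequence of order at most $n$} we mean a sequence $(u_j)_{j\ge0}$ annihilated by a monic polynomial of degree at most $n$ in the shift.

\begin{lemma}\label{lem:hankel}
There are absolute constants $c_0,C_0>0$ with the following property. Let $\vartheta\in[e,e^6]$, let $n,m$ be positive integers with $m\ge C_0n$, and let $1\le x\le e^n$. Suppose that the integers $K_0,\dots,K_{2m}$ satisfy $\sum_{j=0}^{2m}(K_j-x\vartheta^j)^2\le c_0$. Then there is a real algebraic integer $\beta$ of degree at most $n$, whose other conjugates have modulus less than $\vartheta^{1/4}$, such that
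\[
|\beta-\vartheta|\le e^{-m/2},\qquad\log M(\beta)\le\log\beta+Cn/m.
\]
Moreover, $K_0,\dots,K_m$ are the first terms of a recurrence sequence of order at most $n$ which equals $b\beta^j+O(\vartheta^{j/2})$ as $j\to\infty$, for some $b\ne0$.
\end{lemma}

\begin{proof}
Choose $c_0$ so that $(1+e^6)^2\sqrt{c_0}\le1/20$. Then both $\delta_j=K_j-\vartheta K_{j-1}$ and $\delta_{j+1}-\vartheta\delta_j$ are sequences of $\ell^2$ norm at most $1/20$. For $k\le m$ let $\Delta_k=\det(K_{i+j})_{0\le i,j\le k}$. Subtract from each row $\vartheta$ times the previous one, and then do the same with the columns. The first row now has norm at most $2e^n$, and all the others have norm at most $1/10$. Hence $|\Delta_k|\le2e^n10^{-k}$, and so $\Delta_k=0$ for $n\le k\le m$.

Since $\Delta_0=K_0\ne0$, there is $d\in[1,n]$ with $\Delta_{d-1}\ne0$ and $\Delta_d=\dots=\Delta_m=0$. Thus there is a primitive integer polynomial $Q(z)=\sum_{i=0}^dq_iz^i$ with $q_d>0$ such that $R_j:=\sum_iq_iK_{i+j}$ vanishes for $0\le j\le d$. If $R_0=\dots=R_{k-1}=0$ and $d\le k\le m$, then column operations give Kronecker's identity
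\[
\Delta_k=\pm\Delta_{d-1}(R_k/q_d)^{k-d+1}.
\]
By induction, $R_j=0$ for all $0\le j\le m$.

Let $\Lambda\subset\Z^m$ be the lattice spanned by the coefficient vectors of $z^lQ(z)$, $0\le l<m-d$. Landau's inequality gives $\|QF\|_2\ge M(QF)\ge M(Q)$ for every monic real polynomial $F$. By Gram--Schmidt, the covolume of $\Lambda$ is therefore at least $M(Q)^{m-d}$. By Gauss's lemma $\Lambda$ is primitive, so it has the same covolume as the rank $d$ lattice $\Z^m\cap\Lambda^\perp$.

The rows of $(K_{i+j})_{0\le i<d,\,0\le j<m}$ are $d$ linearly independent vectors in $\Z^m\cap\Lambda^\perp$. After the same row operations as before, the first has norm at most $Ce^n\vartheta^m$ and the others have norm at most $1$. Hence $M(Q)^{m-d}\le Ce^n\vartheta^m$, and
\begin{equation}\label{eq:mahler}
\log M(Q)\le\log\vartheta+Cn/m.
\end{equation}

If $C_0$ is large, this shows that at most one root of $Q$, counted with multiplicity, lies within $1/2$ of $\vartheta$. On the other hand, $R_m=0$ implies that
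\[
x\vartheta^m|Q(\vartheta)|\le\|Q\|_2\le2^dM(Q).
\]
So $Q$ has a root $\beta$ with $|\beta-\vartheta|\le C4^ne^{-m}\le e^{-m/2}$, and this root is real and simple. By \eqref{eq:mahler}, $M(Q)/\beta\le e^{Cn/m}<e^{1/4}$. Therefore $q_d=1$, and the remaining roots have modulus less than $\vartheta^{1/4}$.

Finally, extend $K_0,\dots,K_m$ by the recurrence with characteristic polynomial $Q$. The resulting sequence is $b\beta^j+O(\vartheta^{j/2})$. If $b$ were zero it would have order less than $d$, contradicting $\Delta_{d-1}\ne0$.
\end{proof}

When $\theta$ is close to $1$, we can allow a total error proportional to $L$.

\begin{prop}\label{prop:pisot}
There are absolute constants $c_1\in(0,1/64)$ and $A_0\ge1$ with the following property. Let $L\ge1$ and $A\ge A_0$, let $n$ be a positive integer, and suppose that
\begin{equation}\label{eq:bad}
\sum_{0\le j\le AnL}\|x\theta^j\|^2\le c_1L\qquad\text{for some }x\in[1,e^n].
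\end{equation}
Then there is a real algebraic integer $\alpha>1$ such that
\[
\deg\alpha\le8n,\qquad|\alpha-\theta|\le e^{-An/100},\qquad M(\alpha)\le\alpha^{1+A^{-1/2}}\le\theta^2.
\]
\end{prop}

\begin{proof}
Take $c_1\le c_0/4$, and put $m=\lfloor An/50\rfloor$. Let $\ell\in[L,6L]$ be an integer. Splitting \eqref{eq:bad} into residue classes modulo $\ell$, we find $x_\ell\in[1,e^{7n}]$ and integers $K_j^{(\ell)}$ such that
\[
\sum_{j=0}^{6m}\big(K_j^{(\ell)}-x_\ell\theta^{\ell j}\big)^2\le c_1.
\]
If $A_0$ is large, Lemma \ref{lem:hankel} applies with $(\theta^\ell,8n,3m)$ in place of $(\vartheta,n,m)$. Denote by $\beta_\ell$ and $b_\ell$ the numbers it provides.

We claim that $\beta_{g\ell}=\beta_\ell^g$ if $g\in\{2,3\}$ and $\ell,g\ell\in[L,6L]$. Indeed, the lemma also applies to the integers $K_{gj}^{(\ell)}+K_j^{(g\ell)}$, with parameters $(\theta^{g\ell},8n,m)$ and $x=x_\ell+x_{g\ell}$, and gives numbers $\beta'$ and $b'$. Passing to every $g$-th term does not increase the order of a recurrence sequence. Also, a recurrence sequence of order at most $24n$ that begins with $m\ge24n$ zeros vanishes identically. Hence
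\[
b_\ell(\beta_\ell^g)^j+b_{g\ell}\beta_{g\ell}^j-b'(\beta')^j=O(\theta^{g\ell j/2})\qquad\text{as }j\to\infty.
\]
All three coefficients are non-zero and all three bases exceed $\theta^{g\ell/2}$, so the bases coincide. This proves the claim.

Start from the power of two $\ell_2\in[L,2L)$. As long as the current integer is even, halve it if it is at least $2L$, and triple it otherwise. This process stays in $[L,6L]$ and stops at a power of three $\ell_3$. By the claim, there is a real algebraic integer $\alpha>1$ with $\alpha^{\ell_2}=\beta_{\ell_2}$ and $\alpha^{\ell_3}=\beta_{\ell_3}$.

Let $\alpha'$ be a conjugate of $\alpha$ with $(\alpha')^{\ell_2}=\alpha^{\ell_2}$. Then $(\alpha')^{\ell_3}$ is a conjugate of $\beta_{\ell_3}$ of the same modulus, so it equals $\alpha^{\ell_3}$. Since $\ell_2$ and $\ell_3$ are coprime, $\alpha'=\alpha$. We deduce that $\Q(\alpha)=\Q(\beta_{\ell_2})$. Hence $\deg\alpha\le8n$ and
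\[
M(\alpha)=M(\beta_{\ell_2})^{1/\ell_2}\le\alpha^{1+C/A}.
\]
Lastly, $|\alpha^{\ell_2}-\theta^{\ell_2}|\le e^{-m}$ gives $|\alpha-\theta|\le e^{-m}$ and $\alpha\le\theta^{3/2}$. The proposition follows if $A_0$ is large.
\end{proof}

We say that a positive integer $n$ is \emph{$A$-good} if \eqref{eq:bad} fails, that is, if the sum exceeds $c_1L$ for every $x\in[1,e^n]$.

\section{From pointwise decay to integrability}\label{sec:integral}

On its own, Proposition \ref{prop:pisot} can give only logarithmic decay of $\phi$, which is very far from integrability. The next lemma closes the gap. Its proof uses Ginibre's duplication of variables \cite{Gi}, and was suggested by the similar identity for Gaussians on lattices in \cite{RS}.

\begin{lemma}\label{lem:duplicate}
Let $b>0$ and $t_1,\dots,t_N\in\R$. For $v\in\R^N$ put
\[
f_v(s)=\exp\Big(-bs^2-\kappa\sum_{j=1}^N\big(1-\cos(t_js+v_j)\big)\Big),
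\]
and let $Z=\int f_0$ and $\tau=\int_{|s|\ge1}f_0$. Then
\[
\int f_v\le Z\qquad\text{and}\qquad\int f_v\le4\|f_v\|_\infty+2Z^{3/4}\tau^{1/4}.
\]
\end{lemma}

\begin{proof}
The first bound holds because $e^{\kappa\cos y}$ has non-negative Fourier coefficients and a Gaussian has a positive Fourier transform.

The kernel $\exp(2\kappa(y\cdot y'-N))$ on $\R^N$ is positive semidefinite. It therefore equals $\langle\Psi(y),\Psi(y')\rangle$ for a continuous map $\Psi$ into a real Hilbert space. Let
\[
\Gamma_v(u)=e^{-2bu^2}\,\Psi\big((\cos(t_ju+v_j))_{j=1}^N\big).
\]
The formula for a product of two cosines gives
\[
\langle\Gamma_v(u),\Gamma_{v'}(w)\rangle=f_{v+v'}(u+w)\,f_{v-v'}(u-w).
\]
The map $(u,w)\mapsto(u+w,u-w)$ has Jacobian $2$, and $|w|\ge1$ implies that $|u+w|\ge1$ or $|u-w|\ge1$. Therefore
\[
\Big\|\int\Gamma_v\Big\|^2=\frac12\int f_{2v}\int f_0\le\frac{Z^2}2,\qquad\Big\|\int_{|w|\ge1}\Gamma_0\Big\|^2\le\tau Z.
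\]
Write $J=\int f_v$. Separating $|w|<1$ from $|w|\ge1$, we get
\begin{align*}
J^2=2\iint f_v(u+w)f_v(u-w)\,du\,dw&\le4\|f_v\|_\infty J+2\Big\langle\int\Gamma_v,\int_{|w|\ge1}\Gamma_0\Big\rangle\\
&\le4\|f_v\|_\infty J+\sqrt2\,Z^{3/2}\tau^{1/2}.
\end{align*}
This implies the second bound.
\end{proof}

For the rest of the section $B$, and hence $L\ge4B$, is larger than a suitable absolute constant. Put
\[
\ell=\lceil L\rceil,\qquad\lambda=\theta^\ell\in[e,3],\qquad\gamma=\frac{2\pi^2\kappa}{1-a^2}\in[\pi^2B,2\pi^2B],
\]
and define
\[
W_k=\int_{\lambda^k\le|\xi|<\lambda^{k+1}}\phi,\qquad\wt W_n=W_{n-1}+W_n+W_{n+1},\qquad\tau_m=\sum_{0\le k<m}W_k.
\]

\begin{lemma}\label{lem:recursion}
For all $n,m\ge1$,
\begin{equation}\label{eq:rec1}
W_{n+m}\le2\sqrt\gamma\,(2+\tau_m)\,\wt W_n.
\end{equation}
If in addition $n\ge2$, $A\ge1$, $3n$ is $A$-good, $m\ge4An$ and $\tau_m\le2e^{-B/2}$, then
\begin{equation}\label{eq:rec2}
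W_{n+m}\le C\sqrt B\,e^{-8c_1B}\,\wt W_n.
\end{equation}
\end{lemma}

\begin{proof}
Since $|(\log\phi)''|\le2\gamma$, we have $\phi(\zeta+s)\phi(\zeta-s)\ge\phi(\zeta)^2e^{-2\gamma s^2}$. Taking $\zeta=0$ gives the first bound below, and the inequality of arithmetic and geometric means gives the second:
\begin{equation}\label{eq:gauss}
\phi(s)\ge e^{-\gamma s^2},\qquad\phi(\zeta)\le\sqrt\gamma\int_{-1}^1\phi(\zeta+s)e^{-\gamma s^2}\,ds.
\end{equation}
Let $T=\lambda^m$, and define $\phi_m$ as in \eqref{eq:majorant} but with the sum restricted to $j<m\ell$. Then $\phi(\xi)=\phi_m(\xi)\phi(\xi/T)$. Applying \eqref{eq:gauss} to the last factor, we obtain
\begin{equation}\label{eq:split}
W_{n+m}\le\sqrt\gamma\int_{\lambda^{n-1}\le|\zeta|<\lambda^{n+2}}\phi(\zeta)\Big(\int\phi_m(T\zeta+s)e^{-\gamma s^2/T^2}\,ds\Big)d\zeta.
\end{equation}
The inner integrand is a function $f_v$ as in Lemma \ref{lem:duplicate}, with $v$ depending on $\zeta$. By \eqref{eq:gauss}, $f_0\le\phi$. Using once more that the Fourier coefficients are non-negative,
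\[
\int_{|s|\ge T}f_0\le e^{-\gamma/2}\int\phi_m(s)e^{-\gamma s^2/(2T^2)}\,ds\le\sqrt2\,e^{-\gamma/2}Z.
\]
It follows that $Z\le2(2+\tau_m)$ and $\tau\le\tau_m+\sqrt2e^{-\gamma/2}Z$. The first bound of Lemma \ref{lem:duplicate} now gives \eqref{eq:rec1}.

Under the additional assumptions, $Z\le5$ and $\tau\le Ce^{-B/2}$. If $|s|\le T$ and $\zeta$ is in the range of \eqref{eq:split}, then $x=\theta|\zeta+s/T|$ belongs to $[1,e^{3n}]$. Since $3n$ is $A$-good and $m\ell-1\ge3AnL$,
\[
\phi_m(T\zeta+s)\le\exp\Big(-8\kappa\sum_{j=0}^{m\ell-1}\|x\theta^j\|^2\Big)\le e^{-8c_1B}.
\]
If $|s|>T$, then $f_v(s)\le e^{-\gamma}$. Hence $\|f_v\|_\infty\le e^{-8c_1B}$. As $c_1<1/64$, the second bound of Lemma \ref{lem:duplicate} gives $\int f_v\le Ce^{-8c_1B}$, and \eqref{eq:rec2} follows.
\end{proof}

\begin{prop}\label{prop:shells}
Let $A_0\le A\le e^{c_1B/3}$ and $\sigma=c_1B/\log(20A)\ge2$. If all positive integers up to $N$ are $A$-good, then
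\[
W_k\le e^{-B/2}(k+1)^{-\sigma}\qquad\text{for }0\le k\le N.
\]
\end{prop}

\begin{proof}
If $|\xi|\ge1$, then at least $\lfloor L\log3\rfloor\ge L$ of the numbers $a^j|\xi|$ lie in $[1/4,3/4]$, and so $\phi(\xi)\le e^{-B}$. In particular $\wt W_1\le Ce^{-B}$.

We argue by induction on $k$. The inductive hypothesis gives $\tau_m\le2e^{-B/2}$ for $m\le k$. Hence $W_k\le C\sqrt Be^{-B}$: this is clear for $k\le2$, and otherwise follows from \eqref{eq:rec1} with $n=1$. Since $(20A)^\sigma=e^{c_1B}$, this is enough when $k+1\le20A$.

If $k+1>20A$, take $n=\lfloor k/(5A)\rfloor$ and $m=k-n$. Then $2\le n\le k/3$, $n\ge(k+1)/(20A)$ and $m\ge4An$. By the inductive hypothesis,
\[
\wt W_n\le3e^{-B/2}n^{-\sigma}\le3e^{c_1B}e^{-B/2}(k+1)^{-\sigma}.
\]
Now \eqref{eq:rec2} completes the induction, because $C\sqrt Be^{-7c_1B}\le1$.
\end{proof}

\section{Dimension and density for parameters close to $1$}\label{sec:near1}

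Let $D(a)$ be the least degree of an algebraic integer $\alpha$ with $1<M(\alpha)\le a^{-2}$, and set $D(a)=\infty$ if there is no such $\alpha$. We prove a more precise form of Theorem \ref{thm:dim}.

\begin{thm}\label{thm:dim-precise}
There are absolute constants $c,B_0>0$ such that, if $B\ge B_0$, then
\[
\dim_\infty(\nu_a^p)\ge1-D(a)^{-cB}.
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:pisot}, every positive integer less than $D(a)/8$ is $A_0$-good. We apply Proposition \ref{prop:shells} with $A=A_0$, so that $\sigma$ is a constant multiple of $B$. If $D(a)=\infty$, then $\phi$ is integrable and we are done.

Otherwise, let $n=\lceil D(a)/8\rceil-2$. By Northcott's theorem $D(a)\to\infty$ as $a\uparrow1$, so we may assume that $n\ge D(a)^{1/2}$. Proposition \ref{prop:shells} gives $2\sqrt\gamma\,\wt W_n\le\delta:=D(a)^{-\sigma/2}$. By \eqref{eq:rec1},
\[
2+\tau_{k+1}\le(1+\delta)(2+\tau_k)\qquad\text{for all }k>n.
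\]
Since $\lambda\ge e$, we deduce that $\int_{-T}^T|\wh\nu|=O(T^\delta)$ as $T\to\infty$. The claim now follows from Esseen's concentration inequality $\nu([x-r,x+r])\le Cr\int_{-1/r}^{1/r}|\wh\nu|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Dobrowolski \cite{Do} proved that an algebraic integer of degree $d\ge3$ with $M(\alpha)>1$ satisfies $\log M(\alpha)\ge c(\log\log d/\log d)^3$. Hence $\log D(a)\ge cL^{1/3}\log L$ for large $L$. It remains to insert this in Theorem \ref{thm:dim-precise}, noting that $B\ge p_0L/2$ and $L\sim1/(1-a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Take $A=e^{c_1B/3}$. If every $n$ is $A$-good, then $\sum_kW_k<\infty$ by Proposition \ref{prop:shells}, and (1) holds. If some $n$ is not, then Proposition \ref{prop:pisot} gives (2) with $c=c_1/6$, since $An/100\ge A^{1/2}\deg\alpha$ for large $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:continuous}]
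We have to exclude the second alternative of Theorem \ref{thm:dichotomy}. It gives $1<M(\alpha)\le a^{-2}\le e^{1/(2B)}$, which contradicts Lehmer's conjecture when $B$ is large. This proves (i).

In (ii) we have $\alpha\ne\theta$, because $M(\theta)=M(a)>a^{-2}$. Let $d=\deg\alpha$ and $g=\deg a$. Liouville's inequality \cite[Section 1.5]{BG} yields
\[
|\alpha-\theta|\ge2^{-dg}M(\alpha)^{-g}M(a)^{-d}\ge\exp\big(-2d(g+\log M(a))\big).
\]
Thus $e^{cB}\le2(g+\log M(a))$, contrary to the assumption on $B$.
\end{proof}

\section{Fourier decay for algebraic parameters}\label{sec:decay}

Decay like some power of $\log|\xi|$ goes back to Kershner for rational parameters; see \cite{BS} for the case in which $\theta$ is an algebraic integer. We will need every power. For this we use the Subspace Theorem, in the spirit of Corvaja and Zannier \cite{CZ}. Roth's theorem was applied to a related problem about Pisot parameters in \cite{Ng}.

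We recall the statement, which is due to Schmidt and Schlickewei \cite[Section 7.2]{BG}. Let $\mathbb K$ be a number field, with absolute values normalized so that the product formula holds. Let $\mathcal S$ be a finite set of places containing the archimedean ones. For each $w\in\mathcal S$, let $\mathcal L_{w,0},\dots,\mathcal L_{w,r}$ be independent linear forms on $\mathbb K^{r+1}$. Then, for each $\e>0$, the non-zero vectors $\mathbf z$ of $\mathcal S$-integers with
\begin{equation}\label{eq:subspace}
\prod_{w\in\mathcal S}\prod_{i=0}^r|\mathcal L_{w,i}(\mathbf z)|_w\le\operatorname{Ht}(\mathbf z)^{-\e},\qquad\operatorname{Ht}(\mathbf z)=\prod_w\max_i|z_i|_w,
\end{equation}
lie in finitely many proper subspaces of $\mathbb K^{r+1}$.

\begin{thm}\label{thm:decay}
If $a$ is algebraic and $M(a)>1/a$, then for every $q>0$ we have $|\wh\nu(\xi)|=O((\log|\xi|)^{-q})$ as $|\xi|\to\infty$.
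\end{thm}

\begin{proof}
It is enough to find $A$ such that
\begin{equation}\label{eq:diverge}
\sum_{0\le j\le A\log x}\|x\theta^j\|^2\longrightarrow\infty\qquad\text{as }x\to\infty.
\end{equation}
Indeed, write $|\xi|=t\theta^N$ with $t\in[1,\theta)$. The interval $[\sqrt N,N]$ contains at least $c\log N$ disjoint intervals of the form $[n,n+A\log(t\theta^n)]$. Thus \eqref{eq:diverge} shows that $(\log N)^{-1}\sum_{j=0}^N\|t\theta^j\|^2\to\infty$ uniformly in $t$, and we can conclude by \eqref{eq:majorant}.

Let $\mathbb K=\Q(\theta)$, and let $v_0$ be the given real place. We normalize so that $|\theta|_{v_0}=\theta$ and $M(\theta)=\prod_w\max(1,|\theta|_w)$. By assumption there is a place $v\ne v_0$ with $|\theta|_v>1$. Let $\mathcal S$ consist of the archimedean places and those with $|\theta|_w\ne1$. Choose $A$ so that $|\theta|_v^{A/2}\ge e^2$, and put $m=\lceil\frac A2\log x\rceil$.

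Suppose that the sum in \eqref{eq:diverge} is bounded along a sequence $x\to\infty$. Let $K_j$ be an integer nearest to $x\theta^j$. Let $Q(z)=\sum q_iz^i$ be the minimal polynomial of $\theta$ over $\Z$, write $Q(z)/(z-\theta)=\sum b_iz^i$ with $b_i\in\Z[\theta]$, and set
\[
d_j=\sum_iq_iK_{j+i}\in\Z,\qquad y_j=\sum_ib_iK_{j+i}\in\Z[\theta].
\]
Then $y_{j+1}-\theta y_j=d_j$, so that
\[
\theta^{-m}y_m=y_0+\sum_{j<m}d_j\theta^{-j-1}.
\]
Since $Q(\theta)=0$, the sum $\sum_{j<m}d_j^2$ is bounded. So the $d_j$ are bounded, and only boundedly many are non-zero. Pass to a subsequence along which their number and values are constant, and each gap between their positions is either constant or tends to infinity. Grouping the terms at bounded distance, we get
\[
\theta^{-m}y_m=y_0+\sum_{i=1}^r\gamma_i\theta^{-e_i}.
\]
Here $r\ge1$ and $\gamma_i\in\mathbb K$ are fixed (we allow $\gamma_i=0$), while $0\le e_1<\dots<e_r\le m$ and $e_{i+1}-e_i\to\infty$.

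At $v_0$ we have $y_0=Q'(\theta)x+O(1)$. At every other $w\in\mathcal S$ we have $|y_j|_w\le C$. This is clear if $w$ is finite. If $w$ comes from an embedding $\varsigma\ne\mathrm{id}$, it holds because $\sum_i\varsigma(b_i)\theta^i=Q(\theta)/(\theta-\varsigma\theta)=0$.

Consider the vector of $\mathcal S$-integers $\mathbf z=(y_0,\theta^{-e_1},\dots,\theta^{-e_r})$, whose height is at most $x^C$. Let $\mathcal L_{w,i}$ be the coordinate forms, except that $\mathcal L_{v,0}=z_0+\sum_i\gamma_iz_i$. As $\theta$ is an $\mathcal S$-unit, the left side of \eqref{eq:subspace} equals
\[
|\theta^{-m}y_m|_v\prod_{w\in\mathcal S\setminus\{v\}}|y_0|_w\le Cx^{-2}\cdot x.
\]
By the Subspace Theorem, a fixed non-trivial relation $u_0y_0+\sum_iu_i\theta^{-e_i}=0$ holds along a subsequence. Since $|y_0|\to\infty$ in $\R$, we must have $u_0=0$. But then the first non-zero term dominates all the later ones, which is a contradiction.
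\end{proof}

\section{A sharp threshold for entropy}\label{sec:threshold}

In this section and the next, $a$ is algebraic and $h:=h(a,p)>\log\theta$. We denote by $\nu_n$ the law of $S=\sum_{j<n}X_ja^j$.

The excess of entropy forces a positive proportion of $\nu_n$ to be spread out at some scale much finer than $a^n$. This fact underlies \cite{Ho,Va1,KK1}. We show that the proportion can be made arbitrarily close to $1$. The idea of revealing a random set of digits and differentiating in its density comes from the study of erasure channels \cite{KKM}. The variance estimate follows the proof of Talagrand's inequality \cite{Ta}.

\begin{prop}\label{prop:threshold}
There are $\delta,A>0$ with the following property. For every $\e>0$ there is $\eta>0$ such that, for all large $n$, one can find an integer $m\in[(1+\delta)n,An]$ and a random probability measure $\rho$ satisfying:
\begin{enumerate}
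\item $\EE\rho=\nu_n$, and $\rho$ is always supported on an interval of length $a^m$;
\item with probability at least $1-\e$, we have $|\wh\rho(\xi)|\le1-\eta$ for all $\theta^{m-1}\le|\xi|\le\theta^{m+1}$.
\end{enumerate}
\end{prop}

It is essential that $\delta$ and $A$ do not depend on $\e$. We start with two standard tools. First, let $\mu,\mu'$ be finitely supported measures on $\R$, and let $J\ni0$ be a bounded interval. Then
\begin{equation}\label{eq:cover}
\mu\{y:\mu'(y+J)>u\,\mu(y+J)\}\le2\mu'(\R)/u\qquad(u>0),
\end{equation}
because a finite family of intervals has a subfamily of multiplicity at most $2$ with the same union.

Second, consider a product probability measure on $\{*,0,1\}^n$ for which each symbol has probability at least $p_*>0$. Let $f=\sum_Ff_F$ be the orthogonal (Efron--Stein) decomposition of a function $f$, indexed by sets $F$ of coordinates. Put
\[
\|f\|_*^2=\sum_{F\ne\varnothing}\frac{\|f_F\|_2^2}{|F|}\le\|f\|_2^2,\qquad\partial_if(\omega)=f(\omega)-f(\omega^{i\to*}),
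\]
where $\omega^{i\to*}$ is $\omega$ with its $i$-th coordinate replaced by $*$.

\begin{lemma}\label{lem:hyper}
We have $\Var f\le\sum_i\|\partial_if\|_*^2$. If $T\ge1$ and $f$ vanishes outside a set of probability at most $e^{-T}$, then $\|f\|_*^2\le C(p_*)T^{-1}\|f\|_2^2$.
\end{lemma}

\begin{proof}
The first claim holds because $(\partial_if)_F=f_F$ whenever $i\in F$. For the second, let $f_{\le k}=\sum_{|F|\le k}f_F$. The hypercontractive inequality \cite[Chapter 10]{OD} states that $\|f_{\le k}\|_4\le C^k\|f_{\le k}\|_2$, with $C=C(p_*)$. By H\"older's inequality,
\[
\|f_{\le k}\|_2^2=\langle f,f_{\le k}\rangle\le e^{-T/4}\|f\|_2\,C^k\|f_{\le k}\|_2.
\]
Hence $\|f\|_*^2\le(C^{2k}e^{-T/2}+1/k)\|f\|_2^2$, and we take $k=\lceil cT\rceil$ with $c$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:threshold}]
Fix $\delta\in(0,1/4)$ with $h-2\delta\log2>(1+2\delta)\log\theta$. By Liouville's inequality, there is $A\ge2$ such that distinct values of $S$ are at least $a^{An}$ apart. Let $s$ be a large integer, to be chosen in terms of $\e$, and let $n$ be large in terms of $s$. The constants $c,C$ below do not depend on $s$ or $n$.

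\emph{Choice of the scale.} Let $\cE$ be a random subset of $\{0,\dots,n-1\}$ that contains each index independently with probability $t$. Given $R>0$, let $U$ be uniform on $[0,R)$. We take $\cE$, $U$ and $(X_j)$ independent. Let $\cG$ be the $\sigma$-algebra generated by $U$, $\cE$ and $(X_j)_{j\notin\cE}$, and put
\[
Y=\lfloor(S+U)/R\rfloor,\qquad H(t,R)=H(Y\mid\cG).
\]
For $t=1-2\delta$ we have
\[
H(t,a^{(1+2\delta)n})\le(1+2\delta)n\log\theta+C,\qquad H(t,R)\ge(h-2\delta\log2)n\quad\text{if }R\le a^{An}.
\]
The second bound holds because $Y$ and $U$ then determine $S$, while on average only $2\delta n$ digits are revealed. We can pass from the first scale to the second in at most $Cn/s$ steps of ratio $2^{-s}$. Hence there is $R\in[a^{An},a^{(1+2\delta)n}]$ such that, with $r=2^{-s}R$, the function
\[
G(t)=H(t,r)-H(t,R)
\]
satisfies $G(1-2\delta)\ge c_2s$, where $c_2=c_2(a,p)>0$. We fix this $R$.

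Let $Y'=\lfloor(S+U)/r\rfloor$, and let $g=-\log\PP(Y'\mid Y,\cG)\ge0$ be its conditional information. Since $R/r$ is an integer, $G(t)=\EE g$. Given $Y$ there are at most $2^s$ possible values of $Y'$, so
\begin{equation}\label{eq:trivial}
0\le G(t)\le s\log2,\qquad\PP(g>s+u)\le e^{-u}\quad(u\ge0).
\end{equation}

\emph{A formula for $g$.} Define $\omega\in\{*,0,1\}^n$ by $\omega_j=X_j$ if $j\in\cE$, and $\omega_j=*$ otherwise. The variable $V=S+U-RY$ is uniform on $[0,R)$ and independent of $\omega$. For a set $E$ of indices, let $\mu_E$ be the law of $S_E=\sum_{j\in E}X_ja^j$. Then
\begin{equation}\label{eq:g}
g=g(\omega,V)=\log\frac{\mu_\cE(S_\cE+I)}{\mu_\cE(S_\cE+I')},
\end{equation}
where $I=[0,R)-V$ and $I'=[0,r)-(V\bmod r)$. Both intervals contain $0$.

The interval $[-R,R]$ is covered by three translates of $I$. Applying \eqref{eq:cover} with $\mu'$ the sum of three translates of $\mu_\cE$, we see that for every value of $V$,
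\[
0\le\EE\Big[\log\frac{\mu_\cE(S_\cE+[-R,R])}{\mu_\cE(S_\cE+I)}\,\Big|\,V\Big]\le C.
\]
The same holds with $r$ and $I'$ in place of $R$ and $I$. Since the numerators do not involve $V$,
\begin{equation}\label{eq:mean}
|\EE[g\mid V]-G(t)|\le C.
\end{equation}

\emph{The influence of one digit.} Put $\iota_i=\partial_ig$, which vanishes if $i\notin\cE$. If $i\in\cE$, then
\[
e^{-\iota_i}=\frac{\PP(Y'\mid Y,\cG)}{\PP(Y'\mid Y,\cG,X_i)},
\]
and so $\EE e^{-\iota_i}\le1$. Since $e^{-x}-1+x\ge\frac13\min(x^2,|x|)$, we obtain
\[
\EE\min(\iota_i^2,|\iota_i|)\le3\,\EE\iota_i.
\]
The function \eqref{eq:g} does not depend on $t$, so differentiating the product measure gives $tG'(t)=\sum_i\EE\iota_i\ge0$. By \eqref{eq:trivial} and the mean value theorem, we can now fix $t\in[1-2\delta,1-\delta]$ such that
\begin{equation}\label{eq:influence}
G(t)\ge c_2s,\qquad\sum_i\EE\min(\iota_i^2,|\iota_i|)\le Cs.
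\end{equation}

We also need a tail bound. Condition on $V$, on $\cE\ni i$ and on $X_i$, and write $E=\cE\setminus\{i\}$. Then $\iota_i=\log\Lambda_I-\log\Lambda_{I'}$, where
\[
\Lambda_J=\frac{\mu_\cE(S_E+X_ia^i+J)}{\mu_E(S_E+J)}.
\]
We always have $\Lambda_J\ge\min(p,1-p)$. By \eqref{eq:cover}, $\Lambda_J>u$ with conditional probability at most $2/u$. Hence
\begin{equation}\label{eq:tail}
\PP(|\iota_i|>T\mid V)\le Ce^{-T}\qquad(T>0).
\end{equation}

\emph{Concentration.} Let $\bar g=\min(g,s)$ and $T=\sqrt s$, and note that $|\partial_i\bar g|\le\min(|\iota_i|,s)$. Split $\partial_i\bar g$ into its restrictions to $\{|\iota_i|\le T\}$ and to $\{|\iota_i|>T\}$. The squares of these two parts are at most $T\min(\iota_i^2,|\iota_i|)$ and $s\min(\iota_i^2,|\iota_i|)$, respectively. We apply Lemma \ref{lem:hyper} for each value of $V$, using \eqref{eq:tail} for the second part. Together with \eqref{eq:influence}, this gives
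\[
\EE\Var(\bar g\mid V)\le C\Big(T+\frac sT\Big)\sum_i\EE\min(\iota_i^2,|\iota_i|)\le Cs^{3/2}.
\]
By \eqref{eq:trivial}, $\EE(g-\bar g)\le1$. In view of \eqref{eq:mean} and \eqref{eq:influence}, it follows that $\EE[\bar g\mid V]\ge c_2s/2$ outside an event of probability $C/s$. By Chebyshev's inequality,
\[
\PP(g\le\log4)\le Cs^{-1/2}.
\]
We choose $s$ so that the right side is at most $\e/4$.

\emph{Conclusion.} Let $\rho$ be the conditional law of $S$ given $Y$ and $\cG$. It is supported on an interval of length $R$, and $\EE\rho=\nu_n$. If some value of $Y'$ has conditional probability at least $1/4$, then $\PP(g\le\log4\mid Y,\cG)\ge1/4$. This happens with probability at most $\e$. When it does not happen, two independent samples $S_1,S_2$ from $\rho$ satisfy $|S_1-S_2|\ge r$ with probability at least $1/4$. Hence
\[
|\wh\rho(\xi)|^2=\EE\cos2\pi\xi(S_1-S_2)\le1-2(r\xi)^2\qquad\text{for }|\xi|\le1/(2R).
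\]
Let $m$ be the largest integer with $\theta^{m+1}R\le1/2$. Then $R\le a^m$, and $m\in[(1+\delta)n,An]$ for large $n$. Since $r\theta^{m-1}\ge a^32^{-s-1}$, we can take $\eta=a^64^{-s-1}$.
\end{proof}

\section{Absolute continuity for algebraic parameters}\label{sec:ac}

As in \cite{Va1,KK1}, we let about $\log k$ disjoint blocks of digits act at the scale $a^k$. This gains only a small power of $k$. However, Proposition \ref{prop:threshold} makes the gain hold pointwise up to a very small error, and this allows Theorem \ref{thm:decay} to amplify it.

For a function $f$ on $\R$, write $f_{(j)}(y)=\theta^jf(\theta^jy)$. Let $P(y)=1/(\pi(1+y^2))$ be the Poisson kernel. Fix an even Schwartz function $\chi$ such that $\wh\chi=1$ on $[-1,1]$ and $\wh\chi=0$ outside $[-\theta,\theta]$. Put $\psi=\chi-\chi_{(-1)}$, so that $\wh{\psi_{(j)}}$ is supported in $\theta^{j-1}\le|\xi|\le\theta^{j+1}$.

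\begin{lemma}\label{lem:harnack}
There is $b\in(0,1/4)$ such that, for all large $k$ and $k'=k-\lfloor k^b\rfloor$,
\[
P_{(k)}*\nu_{k'}\le C\,P_{(k')}*\nu_{k'}+E,
\]
where $E\ge0$ is a function with $\|E\|_1\le Ck^{-4}$.
\end{lemma}

\begin{proof}
Let $\delta$ and $A$ be as in Proposition \ref{prop:threshold}, and fix an integer $q>A/\delta$. Consider those numbers $n_i=\lceil\sqrt k\rceil q^i$, $i\ge0$, for which $An_i\le k/2$. If there are $w$ of them, then $c\log k\le w\le C\log k$. We can therefore choose $\e$, independently of $k$, so that $(2\sqrt\e)^w\le k^{-5}$. Let $\eta$ and $m_i=m(n_i)$ be given by the proposition. Then choose $b\in(0,1/4)$, again independently of $k$, so that $(1-\eta)^{w/2}\le k^{-4b}$.

Fix $j$ with $k'<j\le k$. The indices in the block $[j-m_i,j-m_i+n_i)$ are at a distance from $j$ that lies in $(\delta n_i,An_i]$. So these blocks are disjoint and contained in $[0,k')$. We apply the proposition, rescaled by $a^{j-m_i}$, independently to each block, and condition on all the remaining digits. This writes $\nu_{k'}=\EE\rho$, where $\rho$ is supported on an interval $I$ of length $wa^j$. The probability that at least half of the blocks fail is at most $2^w\e^{w/2}\le k^{-5}$. Outside this event, $|\wh\rho|\le k^{-4b}$ on the support of $\wh{\psi_{(j)}}$, and so
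\[
|\psi_{(j)}*\rho(y)|\le C\theta^j\min\big\{k^{-4b},\,(1+\theta^j\dist(y,I))^{-4}\big\}\le Ck^{-2b}w^2\,P_{(j)}*\rho(y).
\]
In the last step we bounded the minimum by the geometric mean. Write $u_j=P_{(j)}*\nu_{k'}$ for $k'\le j\le k$. Taking expectations, we get
\begin{equation}\label{eq:pointwise}
|\psi_{(j)}*\nu_{k'}|\le k^{-3b/2}u_j+E_j,\qquad E_j\ge0,\quad\|E_j\|_1\le Ck^{-5}.
\end{equation}

Let $F$ be the convolution of $P$ with the Fej\'er kernel, so that $cP\le F\le CP$ and $\wh F$ is supported in $[-1,1]$. Then
\[
F_{(j)}=F_{(j)}*\chi_{(j)}=F_{(j)}*\Big(\chi_{(k')}+\sum_{k'<i\le j}\psi_{(i)}\Big).
\]
Moreover, $|\chi|\le CP$, and $F_{(j)}*P_{(i)}\le CP_{(i)}$ for $i\le j$. Hence \eqref{eq:pointwise} gives
\[
u_j\le Cu_{k'}+C\sum_{k'<i\le j}\big(k^{-3b/2}u_i+F_{(j)}*E_i\big).
\]
Take the pointwise maximum over $k'<j\le k$. Since $Ck^bk^{-3b/2}\le1/2$ for large $k$, the terms $u_i$ can be absorbed into the left side. The lemma follows with $E=C\sum_{k'<i\le j\le k}F_{(j)}*E_i$.
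\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebraic}]
The sum $\sum_{j<n}X_ja^j$ takes at most $M(a)^ne^{o(n)}$ values \cite{BV2}, so $h\le\log M(a)$. Thus $M(a)>1/a$, and Theorem \ref{thm:decay} applies.

Let $k$ be large and let $k'$ be as in Lemma \ref{lem:harnack}. We have $\nu=\nu_{k'}*\nu'$, where $\nu'$ is a copy of $\nu$ scaled by $a^{k'}$. Since $\wh P$ is smooth and positive away from $0$, there is a Schwartz function $\wt\psi$ with the same Fourier support as $\psi$ such that $\psi=P*\wt\psi$. Then
\[
\psi_{(k)}*\nu=(P_{(k)}*\nu_{k'})*\Phi,\qquad\text{where }\Phi=\wt\psi_{(k)}*\nu'.
\]
The function $\Phi$ satisfies
\[
\|\Phi\|_1\le C,\qquad\int_{|y|\ge Ca^{k'}}|\Phi|\le Ca^{k-k'},\qquad\|\wh\Phi\|_\infty\le C\sup_{|\xi|\ge\theta^{k-k'-1}}|\wh\nu(\xi)|\le Ck^{-2}.
\]
The last bound is Theorem \ref{thm:decay} with exponent $2/b$.

By Lemma \ref{lem:harnack}, $P_{(k)}*\nu_{k'}=f+E'$, where $0\le f\le CP_{(k')}*\nu_{k'}$ and $\|E'\|_1\le Ck^{-4}$. Partition $\R$ into intervals $I$ of length $a^{k'}$, and let $M_I=\int_IP_{(k')}*\nu_{k'}$, so that $\sum_IM_I=1$. The function $P_{(k')}*\nu_{k'}$ varies by at most a constant factor on $I$, and hence $f\le CM_I/|I|$ there. We use the Cauchy--Schwarz inequality and Plancherel's theorem on the $Ca^{k'}$-neighbourhood of $I$, and the tail bound for $\Phi$ outside it:
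\[
\|(f\mathbf 1_I)*\Phi\|_1\le C|I|^{1/2}\|\wh\Phi\|_\infty\|f\mathbf 1_I\|_2+Ca^{k-k'}\|f\mathbf 1_I\|_1\le Ck^{-2}M_I.
\]
Summing over $I$ and adding the contribution of $E'$, we conclude that
\[
\|\psi_{(k)}*\nu\|_1\le Ck^{-2}.
\]
The series $\chi*\nu+\sum_{k\ge1}\psi_{(k)}*\nu$ therefore converges in $L^1$. As it also converges to $\nu$ in the sense of distributions, $\nu$ is absolutely continuous.

Finally, if $a$ is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$, then $h(a,1/2)=\log2$, which exceeds $\log(1/a)$ for $a>1/2$. No rational number in $(0,1)$ is such a root.
\end{proof}

\end{document}
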